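\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Shifts beyond $T^{3/2}$]{Correlations of the squares of the Riemann zeta with shifts beyond $T^{3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate the mean of $|\zeta(1/2+it)|^2|\zeta(1/2+it+i\delta)|^2$ over $[0,T]$, with a power saving, for every shift $\delta\le T^{3/2+1/450-\eps}$. The previous range $T^{3/2-\eps}$, due to Kovaleva, corresponds to the Weyl exponent in Jutila's bound for the spectral mean square of Hecke $L$-functions. We lower that exponent from $1/3$ to $1/3-1/2028$. For almost all shifts we reach $T^{2-\eps}$.
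\end{abstract}

\maketitle

\section{Introduction}

Asymptotic formulas for the even moments of $\zeta(s)$ on the critical line are known only for the second and the fourth moment. In these two cases one can go on to ask how far the factors may be moved apart before the formula is lost.

\subsection{Shifted averages}
Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} predicted the main term of every shifted moment. For two zeta factors, Ingham \cite{Ing} treated bounded shifts and Bettin \cite{Bet} shifts up to $T^{2-\eps}$. For four factors and small shifts the formula goes back to Motohashi \cite{Mot93}. We study
\[
\mM(T;\delta)=\int_0^T|\zeta(1/2+it)|^2|\zeta(1/2+it+i\delta)|^2dt\,,\qquad\delta>0\,.
\]
The average with two shifts $0\le\alpha<\beta$ equals $\mM(T+\alpha;\beta-\alpha)-\mM(\alpha;\beta-\alpha)$, so nothing is lost by using one.

Let $\gamma_0$ be Euler's constant and put
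\[
h(s)=e^{2\gamma_0s}\frac{\zeta(1+s+i\delta)\zeta(1+s-i\delta)}{\zeta(2+2s)}\,,\qquad
h^*(s)=h(s)-\frac{2se^{2\gamma_0s}\zeta(1+2s)}{(s^2+\delta^2)\zeta(2+2s)}\,,
\]
\begin{multline*}
Q_2(t;\delta)=2\re\sum_{s\in\{0,i\delta\}}\res_s\frac{\zeta^4(1+s)}{\zeta(2+2s)}\frac{(t/2\pi)^s}{s-i\delta}\\
+\frac{\partial^2}{\partial s_1\partial s_2}h^*(s_1+s_2)\Big(\frac t{2\pi}\Big)^{s_1}\Big(\frac{t+\delta}{2\pi}\Big)^{s_2}\bigg|_{s_1=s_2=0}.
\end{multline*}
Write $\mM(T;\delta)=\int_1^TQ_2(t;\delta)dt+E(T;\delta)$. Kovaleva \cite[Theorem 1.1]{Kov} proved that
\begin{equation}\label{eq:Kov}
E(T;\delta)\ll T^{2/3+\eps}+T^{1/2+\eps}\delta^{1/3}+\delta^{1/2},
\end{equation}
which gives an asymptotic formula for $\delta\le T^{3/2-\eps}$. The same threshold appears if one wants only the upper bound $\mM(T;\delta)\ll T^{1+\eps}$ and uses Cauchy's inequality with Iwaniec's fourth moment bound on $[\delta,\delta+\delta^{2/3}]$ \cite{Iwa}. We know of no earlier result, even an upper bound of this order, valid for all shifts in a larger power range.

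Throughout the paper
\[
\theta=\frac{225}{676}=\frac13-\frac1{2028}\,,\qquad\text{so that}\qquad\frac1{2\theta}=\frac32+\frac1{450}\,.
\]

\begin{thm}\label{thm:A}
For all $T\ge10$ and $\delta>0$,
\[
E(T;\delta)\ll(T+\delta)^\eps\big(T^{2/3}+T^{1/2}\delta^{\theta}+\delta^{1/2}\big)\,.
\]
In particular, the asymptotic formula holds with a power saving for $\delta\le T^{3/2+1/450-\eps}$.
\end{thm}

\begin{cor}\label{cor:A}
Uniformly for $T^{1/2}\le\delta\le T^{3/2+1/450-\eps}$,
\[
\mM(T;\delta)\sim\frac{|\zeta(1+i\delta)|^2}{\zeta(2)}\,T\log T\log(T+\delta)\,.
\]
\end{cor}

The numerical gain is small. One would like to have Bettin's range $\delta\le T^{2-\eps}$, and we are not able to prove this for every shift. We do obtain it for almost every shift.

\begin{thm}\label{thm:avg}
For $T^{1/2}\le Y\le T^2$,
\[
\frac1Y\int_Y^{2Y}|E(T;\delta)|\,d\delta\ll\big(T(T+Y)\big)^{1/3+\eps}.
\]
\end{thm}

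\subsection{Spectral mean squares}
Let $f$ run over the Hecke cusp forms for $\mathrm{SL}_2(\ZZ)$, both Maass and holomorphic. Let $\kappa_f$ be the spectral parameter, $\alpha_f$ the harmonic weight and $H_f$ the $L$-function of $f$. The middle term of \eqref{eq:Kov} comes from Jutila's bound \cite{Jut04}, which is the following statement with $1/3$ in place of $\theta$.

\begin{thm}\label{thm:B}
For $1\le K\le t/2$,
\[
\sum_{\kappa_f\le K}\alpha_f|H_f(1/2+it)|^2\ll t^\eps\big(K^2+t^{2\theta}\big)\,.
\]
\end{thm}

For a fixed form, the stronger bound $H_f(1/2+it)\ll_f t^{1/3-1/174+\eps}$ is given by Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}. Such a pointwise bound does not suffice here, because about $t^{1/3}$ forms contribute at $t=\delta=T^{3/2}$. We do not use their result. Reaching $T^{2-\eps}$ by our method would require the exponent $1/4$ in Theorem \ref{thm:B}.

\subsection{Outline of the paper}
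Section \ref{sec:prelim} collects the results that we quote. Theorem \ref{thm:B} reduces to an exponential sum over matrices in $\mathrm{SL}_2(\ZZ)$, for which the trivial bound gives exactly Jutila's exponent. We turn this sum into bilinear forms over points of the plane about which we know only that they are well spaced on average.

In Section \ref{sec:bilinear} we show that spacing alone forces cancellation. We follow Vinogradov's method, applying H\"older's inequality in both variables, with the decoupling theorem of Guo and Zorin-Kranich \cite{GZK} in place of his mean value theorem.

Section \ref{sec:matrices} treats the matrix sum. The points that occur are the Farey data of Jutila's transformation method \cite{Jut87}, and our count of close pairs is a version of the second spacing problem of Bombieri and Iwaniec \cite{BI}. Unbalanced matrices are handled by a derivative test, in the spirit of Holowinsky, Munshi and Qi \cite{HMQ}.

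In Section \ref{sec:mean} we deduce Theorem \ref{thm:B} by writing Hecke sums as periods of suitable vectors, as in Venkatesh \cite{Ven}. In Section \ref{sec:large} we return to zeta. The pairing of the four factors and the use of Motohashi's divisor formula are taken from \cite{Kov}, but we derive the expansion afresh. We use \eqref{eq:Kov} only for $\delta\le T^{1/2}$.

\subsection*{Notation}
We write $e(x)=e^{2\pi ix}$. The small number $\eps>0$ may change from line to line, and implied constants may depend on it. A quantity is \emph{negligible} if it is smaller than every fixed negative power of the main parameter. A smooth function is \emph{inert} if its support lies in a fixed compact set and each of its derivatives is bounded uniformly in all parameters.

\section{Spectral theory and Motohashi's formula}\label{sec:prelim}

\subsection{Basic spectral theory}
For a Maass form $f$ the Laplace eigenvalue is $1/4+\kappa_f^2$. For a holomorphic form of weight $2k$ we put $\kappa_f=k-1/2$. The normalised Hecke eigenvalues $\lambda_f(r)$ are real, and $H_f(s)=\sum\lambda_f(r)r^{-s}$. The weights are those of \cite{Mot94} and satisfy $\alpha_f\asymp1/L(1,\mathrm{Ad}f)$. The spectral large sieve \cite[Theorem 2]{DI} gives
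\begin{equation}\label{eq:fourth}
\sum_{\kappa_f\le K}\alpha_f\big(1+H_f(1/2)^4\big)\ll K^{2+\eps}.
\end{equation}

Let $G=\mathrm{SL}_2(\RR)$, $\Gamma=\mathrm{SL}_2(\ZZ)$, and
\[
n(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\quad
a(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad
\bar n(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix}.
\]
In the coordinates $\pm n(\xi)a(y)\bar n(z)$, Haar measure is $y^{-2}d\xi\,dy\,dz$. For a function $\phi$ on $G$ write $\phi'(g)=\partial_z\phi(g\bar n(z))|_{z=0}$. Distinct forms $f$ generate orthogonal subspaces of $L^2(\Gamma\backslash G)$.

\begin{lem}[Kirillov model]\label{lem:kir}
Fix $V\in C_c^\infty(0,\infty)$. The subspace generated by $f$ contains a smooth vector $\phi_f$ with
\[
\phi_f(n(\xi)a(y))=\sum_{r\ge1}\frac{\lambda_f(r)}{r^{1/2}}V(ry)e(r\xi)\,,\qquad
\|\phi_f\|^2\ll\alpha_f^{-1},\qquad\|\phi_f'\|^2\ll\kappa_f^4\alpha_f^{-1}.
\]
\end{lem}

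The existence of $\phi_f$ and the relation $\alpha_f\|\phi_f\|^2\asymp\int|V|^2dy/y$ are standard; see \cite{BM} or \cite[Section 2]{BH}. For the last bound, the Casimir operator is $y^2\partial_y^2+y\partial_\xi\partial_z$. Hence $\phi_f'$ is the vector attached to $-(y^2V''+(1/4\pm\kappa_f^2)V)/2\pi iy$.

\subsection{Correlations of the divisor function}
For $x>0$ define $\rho>0$ by $\cosh\rho=1+2x$. For $\re z\ge0$ let
\begin{equation}\label{eq:kernel}
\begin{aligned}
k_z(x)&=\frac{\Gamma^2(1/2+z)}{\Gamma(1+2z)}x^{-1/2-z}{}_2F_1(1/2+z,1/2+z,1+2z;-1/x)\\
&=e^{-z\rho}\int_0^\infty\frac{e^{-zv}dv}{\sqrt{\sinh(\rho+v/2)\sinh(v/2)}}\,.
\end{aligned}
\end{equation}
This is twice the Legendre function of the second kind of degree $z-1/2$ at $1+2x$ \cite[Chapter 7]{Leb}. In particular $(x(1+x)k_z')'=(z^2-1/4)k_z$. Put
\[
\Xi(z;U)=\int_0^\infty U(x)k_z(x)dx\,,\qquad
\Theta(y;U)=\frac14\sum_\pm\Big(1\pm\frac i{\sinh\pi y}\Big)\Xi(\pm iy;U)\,.
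\]
Let $\Theta_f(U)=\Theta(\kappa_f;U)$ for Maass forms, and $\Theta_f(U)=\frac14(-1)^k\Xi(\kappa_f;U)$ in weight $2k$. Finally, with $s=s_1+s_2$, let
\[
m(x,r)=\frac{\partial^2}{\partial s_1\partial s_2}\frac{e^{2\gamma_0s}\sigma_{1+2s}(r)}{r^s\zeta(2+2s)}x^{s_1}(1+x)^{s_2}\bigg|_{s_1=s_2=0}.
\]

\begin{thm}[Motohashi \cite{Mot94}]\label{thm:moto}
For $U\in C_c^\infty(0,\infty)$ and $r\ge1$,
\begin{multline*}
\sum_{n\ge1}d(n)d(n+r)U(n/r)=\int_0^\infty m(x,r)U(x)dx+r^{1/2}\sum_f\alpha_f\lambda_f(r)H_f(1/2)^2\Theta_f(U)\\
+\frac{r^{1/2}}\pi\int_{-\infty}^\infty\frac{r^{-iy}\sigma_{2iy}(r)|\zeta(1/2+iy)|^4}{|\zeta(1+2iy)|^2}\Theta(y;U)dy\,.
\end{multline*}
\end{thm}

\subsection{Technical lemmas}

\begin{lem}[Double large sieve {\cite[Lemma 2.4]{BI}}]\label{lem:dls}
Let $\mathbf x$ and $\mathbf y$ run over finite families in $\RR^n$ with $|x_i|\le X_i$ and $|y_i|\le Y_i$. Let $J_1$ count the pairs $\mathbf x,\mathbf x'$ with $|x_i-x_i'|\le1/Y_i$ for all $i$. Let $J_2$ count the pairs $\mathbf y,\mathbf y'$ with $|y_i-y_i'|\le1/X_i$ for all $i$. For coefficients bounded by $1$,
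\[
\Big|\sum_{\mathbf x,\mathbf y}\alpha_{\mathbf x}\beta_{\mathbf y}e(\mathbf x\cdot\mathbf y)\Big|^2\ll_nJ_1J_2\prod_{i\le n}(1+X_iY_i)\,.
\]
\end{lem}

For $x=(s,w)\in\RR^2$ and $\nu=(i,j)$ write $x^\nu=s^iw^j$. For $2\le n\le k\le n+1$ let
\[
\mD(n,k)=\{(i,j):0\le i\le n,\ 0\le j\le2,\ 1\le i+j\le k\}\,.
\]

\begin{lem}[Decoupling \cite{GZK}]\label{lem:dec}
Let $\mD=\mD(n,k)$, $\mathcal K=\sum_{(i,j)\in\mD}(i+j)$ and $p\ge\mathcal K$. Divide a dyadic square of side $\rho_0\le1$, lying in a fixed bounded region, into dyadic squares $B$ of side $\rho$. Suppose that $g_B:\RR^\mD\to\mathbb C$ has Fourier support within $O(\rho^k)$ of $\{(x^\nu)_{\nu\in\mD}:x\in B\}$. Then
\[
\Big\|\sum_Bg_B\Big\|_p^p\ll(\rho_0/\rho)^{2p-\mathcal K-2+\eps}\sum_B\|g_B\|_p^p\,.
\]
\end{lem}

For the unit square this is the two-dimensional case of the main theorem of \cite{GZK}. The general case follows by an affine change of variables of norm $O(\rho_0^{-k})$.

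\begin{lem}[Heath-Brown {\cite[Theorem 1]{HB}}]\label{lem:HB}
Let $k\ge4$ and $P^{-2}\le\lambda\le P^{-1}$. If $g$ is smooth and real with $|g^{(k)}|\asymp\lambda$ on an interval $I$ of length $O(P)$, then
\[
\sum_{n\in I}e(g(n))\ll P^{1-1/k(k-1)+\eps}.
\]
\end{lem}

\begin{lem}[Stationary phase \cite{KPY}]\label{lem:sp}
Let $V(x,\mathbf y)$ be inert. Suppose that, on a fixed box containing its support, all derivatives of the real function $\vartheta$ are $O(F)$, $|\partial_x^2\vartheta|\gg F$, and $\partial_x\vartheta$ vanishes at $x_0(\mathbf y)$. Then, with $V^*$ inert,
\[
\int V(x,\mathbf y)e^{i\vartheta(x,\mathbf y)}dx=F^{-1/2}e^{i\vartheta(x_0(\mathbf y),\mathbf y)}V^*(\mathbf y)+O_A(F^{-A})\,.
\]
\end{lem}

\section{Groundwork: a bilinear form}\label{sec:bilinear}

In this section $Z$ is large and all points $x=(s,w)$ lie in a fixed bounded subset of $\RR^2$. A finite family of points is \emph{well spaced} if each square of side $Z^{-5/2}$ contains $O(1)$ of its members. For $\nu=(i,j)$ put
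\[
F_\nu=Z^{13-2i-j}.
\]

\begin{lem}\label{lem:energy}
If $\mX$ is well spaced, then the number $J$ of $(x_1,\dots,x_{44})\in\mX^{44}$ with
\[
\sum_{l\le22}(x_l^\nu-x_{22+l}^\nu)\ll F_\nu^{-1}\qquad\text{for all }\nu\in\mD(5,5)
\]
is $O(Z^{150+\eps})$.
\end{lem}

\begin{proof}
Choose a Schwartz function $\eta$ on $\RR^{\mD(5,5)}$ whose Fourier transform is non-negative, compactly supported, and at least $1$ on a large ball. For $B\subseteq\RR^2$ put
\[
g_B(u)=\eta\big((u_\nu/F_\nu)_\nu\big)\sum_{x\in\mX\cap B}e\Big(\sum_\nu u_\nu x^\nu\Big).
\]
Expanding the power gives $J\prod F_\nu\ll\|g_{\RR^2}\|_{44}^{44}$.

We start from $O(1)$ unit squares and apply Lemma \ref{lem:dec} six times with $p=44$. At step $l$ we use only the variables indexed by $\mD(n_l,k_l)$, and integrate the resulting inequality over the others. We pass to squares of dyadic side $\asymp Z^{-v_l}$, where $v_0=0$ and
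\[
\begin{array}{c|cccccc}
l&1&2&3&4&5&6\\\hline
(n_l,k_l)&(5,5)&(4,5)&(4,4)&(3,4)&(3,3)&(2,3)\\
\mathcal K_l&44&39&29&25&17&14\\
\min F_\nu&Z^3&Z^4&Z^5&Z^6&Z^7&Z^8\\
v_l&3/5&4/5&5/4&3/2&7/3&5/2
\end{array}
\]
The minimum is taken over $\mD(n_l,k_l)$. In every column it is at least $Z^{k_lv_l}$, so the condition on the Fourier support holds.

Bounding the sum over subsquares by their number times the largest term, step $l$ costs a factor $Z^{(88-\mathcal K_l)(v_l-v_{l-1})+\eps}$. Each final square contains $O(1)$ points, so it has $\|g_B\|_{44}^{44}\ll\prod F_\nu$. Since
\[
\sum_l\mathcal K_l(v_l-v_{l-1})=\frac{132}5+\frac{39}5+\frac{261}{20}+\frac{25}4+\frac{85}6+\frac73=70\,,
\]
we obtain $J\ll Z^{220-70+\eps}$.
\end{proof}

For any finite family $\mX$, let $\mN(\mX)$ be the number of ordered pairs of its members at distance at most $Z^{-5/2}$, including the diagonal pairs.

\begin{prop}\label{prop:bil}
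Let $\mX,\mY$ be finite families, let $|\alpha_x|,|\beta_y|\le1$, and let $\lambda$ be real with $|\lambda|\asymp1$. Then
\[
\mathcal B:=\sum_{x=(s,w)\in\mX}\ \sum_{y=(s',w')\in\mY}\alpha_x\beta_y\,e\Big(\frac{\lambda Z^{12}(w+w')^2}{1-(s+s')/Z}\Big)\ll Z^{5-2/75}\big(\mN(\mX)\mN(\mY)\big)^{1/2}.
\]
\end{prop}

\begin{proof}
Suppose first that both families are well spaced. The map $(s,w)\mapsto(\tilde s,\tilde w)=(s,w)/(1-s/Z)$ is bi-Lipschitz, and
\[
\frac{(w+w')^2}{1-(s+s')/Z}=\frac{w^2}{1-s/Z}+\frac{w'^2}{1-s'/Z}+\frac{2\tilde w\tilde w'+(\tilde w^2\tilde s'+\tilde s\tilde w'^2)/Z}{1-\tilde s\tilde s'/Z^2}\,.
\]
Absorb the first two terms into the coefficients, expand the last denominator, and drop the tildes. Up to $O(Z^{-2})$ the phase becomes
\[
\Psi(x,y)=\lambda\sum_{i=0}^6\Big(2Z^{12-2i}x^{(i,1)}y^{(i,1)}+Z^{11-2i}x^{(i,2)}y^{(i+1,0)}+Z^{11-2i}x^{(i+1,0)}y^{(i,2)}\Big).
\]
The truncation changes $\mathcal B$ by $O(Z^{-2}|\mX||\mY|)$, which is admissible in \eqref{eq:spaced} below. The coefficient of each term $x^\nu y^\mu$ has size $F_\nu=F_\mu$. The product of $1+F_\nu$ over the $21$ terms is $\ll Z^{42+36+36}=Z^{114}$.

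Apply H\"older's inequality with exponent $22$, first in $x$ and then in the resulting tuples of $y$. For some coefficients bounded by $1$ this gives
\[
|\mathcal B|^{484}\le(|\mX||\mY|)^{462}\Big|\sum_{\mathbf x\in\mX^{22}}\sum_{\mathbf y\in\mY^{22}}\alpha_{\mathbf x}\beta_{\mathbf y}\,e\Big(\sum_{l,m\le22}\Psi(x_l,y_m)\Big)\Big|\,.
\]
The phase is a diagonal bilinear form in the power sums $\sum_lx_l^\nu$ and $\sum_my_m^\mu$. Lemmas \ref{lem:dls} and \ref{lem:energy} therefore give
\[
|\mathcal B|^{968}\ll(|\mX||\mY|)^{924}Z^{114+150+150+\eps}=(|\mX||\mY|)^{924}Z^{440-26+\eps}.
\]
As $26/968>2/75$, we conclude that
\begin{equation}\label{eq:spaced}
\mathcal B\ll Z^{10-2/75}\big(|\mX|/Z^5\big)^{21/22}\big(|\mY|/Z^5\big)^{21/22}.
\end{equation}

In general, take a grid of side $Z^{-5/2}/2$ and split $\mX$ into layers $\mX_l$. Here $\mX_l$ has one point from each cell containing at least $l$ points. The layers are well spaced, and $|\mX_l|\ll\min\{Z^5,\mN(\mX)/l^2\}$. Hence
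\[
\sum_l\big(|\mX_l|/Z^5\big)^{21/22}\ll\big(\mN(\mX)/Z^5\big)^{1/2}.
\]
Do the same for $\mY$ and sum \eqref{eq:spaced} over all pairs of layers.
\end{proof}

\section{A sum over the modular group}\label{sec:matrices}

In this section and the next we write elements of $G$ as
$\gamma=\left(\begin{smallmatrix}a&-b\\c&-d\end{smallmatrix}\right)$, so that $bc-ad=1$. For $\mathcal W$ inert on $(0,\infty)^3$ put
\[
\mS^\pm=\sum_{\gamma\in\Gamma}\mathcal W\Big(\frac aX,\frac dX,\frac{cP}X\Big)\Big(\frac da\Big)^{it}\exp\Big(\pm\frac{2it}{\sqrt{ad}}\Big).
\]
The sum is empty unless $P\ll X$, and the divisor bound gives $\mS^\pm\ll X^{2+\eps}$.

\begin{prop}\label{prop:S}
Let $t^{1/3}\le X\ll t^{1-2\theta}$, $P\ge t^{-\eps}$ and $F=t/X$. Then
\[
\mS^\pm\ll t^{2\eps}X^2F^{-1/450}.
\]
\end{prop}

Put $Z=F^{1/12}$, so that $X\ge Z^6$ and $F^{1/450}=Z^{2/75}$. The proof has two cases, according to the size of $P$.

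\subsection{Unbalanced matrices}
Suppose that $P\ge Z^{5/2}$. Fix $c$ and $d$, which can be done in $O(X^2/P)$ ways. Then $a=a_0+cn$, where $n$ runs over an interval of length $O(P)$. The $k$-th derivative of the phase in $n$ has size $tP^{-k}$, because the logarithmic term dominates.

Choose $k$ with $P^{k-2}<t\le P^{k-1}$. Since $P\ll t^{1-2\theta}$ and $t\ll F^{1/2\theta}\le P^{7.3}$, we have $4\le k\le9$. Lemma \ref{lem:HB} and partial summation give
\[
\mS^\pm\ll X^2P^{-1/72+\eps}\ll X^2Z^{-5/144+\eps},
\]
which suffices because $5/144>2/75$.

\subsection{Balanced matrices}
Suppose that $P\le Z^{5/2}$, and put $Q=(X/P)^{1/2}$. We use the coordinates
\[
h=\begin{pmatrix}p&ps-1/(2q)\\q&qs+1/(2p)\end{pmatrix},\qquad m=pq\,,
\]
on $G$, in which $dh=dp\,dq\,ds$ is a Haar measure. Let $h_1=\gamma h_2$, $\sigma=s_2-s_1$ and $\mu=1/(2m_1)+1/(2m_2)$. Multiplying out gives
\begin{gather}
a=p_1q_2(\sigma+\mu),\quad d=q_1p_2(\sigma-\mu),\quad c=q_1q_2\Big(\sigma+\frac1{2m_2}-\frac1{2m_1}\Big),\label{eq:entries}\\
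cp_1=aq_1-q_2,\qquad cp_2=q_1+dq_2\,.\label{eq:p}
\end{gather}
For fixed $\gamma$ with $c\ne0$ it follows that $dh_2=|c|^{-1}dq_1\,dq_2\,ds_2$.

Let $\Omega\subset G$ be the set where $Q\le q\le2Q$, $m\asymp X$ and $s\ll1$. For $g\in\Gamma\backslash G$ let $\mN(g)$ be the number of pairs $h_1,h_2\in\Gamma g\cap\Omega$ with
\begin{equation}\label{eq:close}
s_1-s_2\ll Z^{-7/2},\qquad m_1-m_2\ll XZ^{-5/2}.
\end{equation}

\begin{lem}\label{lem:pairs}
We have $\int_{\Gamma\backslash G}\mN(g)dg\ll t^{2\eps}X^2Z^{-6}$.
\end{lem}

\begin{proof}
By unfolding, the integral is the sum over $\gamma\in\Gamma$ of the measure of those $h_2\in\Omega$ for which $h_1=\gamma h_2$ lies in $\Omega$ and \eqref{eq:close} holds.

If $c=0$, then $\gamma=n(k)$ and $m_1-m_2=kq_2^2$, so $k\ll PZ^{-5/2}\le1$. These terms contribute $\ll\mathrm{vol}(\Omega)\ll X\le X^2Z^{-6}$.

If $c\ne0$, then $c\ll Q^2Z^{-7/2}$ by \eqref{eq:entries}, and $a,d\ll|c|P+1$ by \eqref{eq:p}. As $ad\equiv-1\pmod c$, there are $O(|c|(1+P)^2)$ matrices for each $c$. By \eqref{eq:p},
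\[
m_1-m_2=(aq_1^2-2q_1q_2-dq_2^2)/c\,,
\]
and its derivative in $q_1$ is $2p_1\asymp X/Q$. Thus for fixed $q_2$ the variable $q_1$ lies in a set of measure $O(QZ^{-5/2})$. Each matrix therefore contributes $O(Q^2Z^{-5/2}/|c|)$, and the total is
\[
\ll(1+P)^2Q^4Z^{-6}\ll t^{2\eps}X^2Z^{-6}.\qedhere
\]
\end{proof}

We now finish the proof of Proposition \ref{prop:S}. Fix a smooth $u$ supported in $[1,2]$ with integral $1$. For every $\gamma$ occurring in $\mS^\pm$,
\[
\frac c{Q^2}\int_Gu(q_1/Q)u(q_2/Q)u(s_2)\,dh_2=1\,.
\]
On the support of the integrand, \eqref{eq:p} gives $p_1,p_2\asymp PQ$, and then \eqref{eq:entries} gives $\sigma\asymp1$. Put $w_i=(X/m_i)^{1/2}$. By \eqref{eq:entries},
\[
t\log\frac da\pm\frac{2t}{\sqrt{ad}}=t\log\frac{q_1p_2}{p_1q_2}-F\,\frac{(w_1\mp w_2)^2}{s_2-s_1}+R\,.
\]
Here $R$ and its derivatives in the variables $p_i/PQ$, $q_i/Q$, $s_i$ are $O(t/X^3)=O(1)$. Inserting the integral into $\mS^\pm$ and folding, we find
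\[
\mS^\pm=\int_{\Gamma\backslash G}\sum_{h_1,h_2\in\Gamma g\cap\Omega}\mathcal W_1\cdot\Big(\frac{q_1p_2}{p_1q_2}\Big)^{it}\exp\Big(-iF\frac{(w_1\mp w_2)^2}{s_2-s_1}\Big)dg\,,
\]
where $\mathcal W_1$ is inert in those six variables and vanishes unless $s_2-s_1\asymp1$.

Cut the range of $s$ into $O(Z)$ intervals $I$ of length $1/Z$. Let $\mN_I(g)$ count the pairs in $\mN(g)$ with both $s$-coordinates in $I$. Only intervals $I,J$ whose centres satisfy $\sigma_0=s_J-s_I\asymp1$ contribute to the double sum. For these write
\[
s_1=s_I+\sigma_0s/Z,\qquad s_2=s_J-\sigma_0s'/Z,\qquad w=w_1,\qquad w'=\mp w_2\,.
\]
Separate the variables in $\mathcal W_1$ by an absolutely convergent Fourier series. Proposition \ref{prop:bil}, with $\lambda=-1/(2\pi\sigma_0)$, then bounds the contribution of $I,J$ by
\[
O\big(Z^{5-2/75}(\mN_I(g)\mN_J(g))^{1/2}\big)\,.
\]
By Cauchy's inequality the sum over $I,J$ is $O(Z^{6-2/75}\mN(g))$. Lemma \ref{lem:pairs} completes the proof.\qed

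\section{The spectral mean square}\label{sec:mean}

We prove Theorem \ref{thm:B}. We may assume that $t$ is large, and we put $L=K^2+t^{2\theta}$.

For $\kappa_f\le t/2$ the analytic conductor of $H_f(1/2+it)$ is $\asymp t^2$. Use the approximate functional equation \cite[Theorem 5.3]{IK}, make a dyadic partition, and write the weight as a Mellin integral on the line $\eps$. This gives
\begin{equation}\label{eq:afe}
H_f(1/2+it)\ll1+t^\eps\sum_{N}\int_{|v|\le\log t}|S_f(N,t+v)|\,dv\,,
\end{equation}
where $N\le t^{1+\eps}$ runs over powers of $2$, and
\[
S_f(N,t)=\sum_r\frac{\lambda_f(r)}{r^{1/2}}r^{it}V_0(r/N)
\]
with a fixed smooth $V_0$ supported in $[1/2,2]$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
\sum_{\kappa_f\le K}\alpha_f|S_f(N,t)|^2\ll t^\eps L\,.
\end{equation}

\subsection{A Poincar\'e series}
Put $P=t/N$. By Lemma \ref{lem:sp} and integration by parts, there is an inert $V_1$ on $(0,\infty)$ with
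\[
\int r^{it}V_0(r/N)e(-r\xi)dr=Nt^{-1/2}\xi^{-it}V_1(\xi/P)+O_A\big((t+|\xi|)^{-A}\big)\,.
\]
Take $V=1$ on $[1/2,4]$ in Lemma \ref{lem:kir}. By Fourier inversion, for every $y\in[1/N,2/N]$,
\[
S_f(N,t)=Nt^{-1/2}\int\phi_f(n(\xi)a(y))\xi^{-it}V_1(\xi/P)d\xi+O(t^{-10})\,.
\]
Average over $y$ against $N^{-1}V_2(Ny)y^{-2}dy$, where $V_2\ge0$ is smooth and supported in $[1,2]$ with $\int V_2(y)y^{-2}dy=1$. Next fix a real $\omega\in C_c^\infty(\RR)$ with $\omega(0)=1$, and insert
\[
\phi_f(g)=-L\int_0^\infty\big(\omega'(Lz)\phi_f+\omega(Lz)L^{-1}\phi_f'\big)(g\bar n(z))\,dz\,.
\]
For $i=0,1$ let $\omega_i=\omega^{(i)}\mathbf 1_{(0,\infty)}$ and
\[
\varphi_i(\pm n(\xi)a(y)\bar n(z))=\xi^{-it}V_1(\xi/P)V_2(Ny)\omega_i(Lz),\qquad
\mathcal P_i(g)=\sum_{\gamma\in\Gamma}\varphi_i(\gamma g)\,.
\]
We have shown that
\[
S_f(N,t)\ll Lt^{-1/2}\big(|\langle\phi_f,\overline{\mathcal P_1}\rangle|+|\langle L^{-1}\phi_f',\overline{\mathcal P_0}\rangle|\big)+t^{-10}.
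\]
Since $K^2\le L$, both $\phi_f$ and $L^{-1}\phi_f'$ have norm $O(\alpha_f^{-1/2})$. By Bessel's inequality, \eqref{eq:goal} follows from the next lemma.

\subsection{Diagonal and off-diagonal terms}

\begin{lem}\label{lem:norm}
For $i=0,1$ we have $(L/t)\|\mathcal P_i\|^2\ll t^\eps$.
\end{lem}

\begin{proof}
Unfolding gives $(L/t)\|\mathcal P_i\|^2=\sum_\gamma I(\gamma)$, where
\[
I(\gamma)=\frac Lt\int_G\varphi_i(\gamma g)\overline{\varphi_i(g)}dg\,.
\]
For $\gamma=\pm n(k)$, integration by parts in $\xi$ gives $I(\gamma)\ll(1+N|k|)^{-2}$. These terms contribute $O(1)$.

For the other terms we may take $c>0$. With $j=c\xi-d$ we have
\[
\gamma n(\xi)a(y)=\pm n(\gamma\xi)a(y/j^2)\bar n(cy/j),\qquad\xi=\frac{d+j}c,\qquad\gamma\xi=\frac{a-1/j}c\,.
\]
Thus, up to an absolute constant,
\[
I(\gamma)=\frac1{cP}\int\Big(\frac{d+j}{a-1/j}\Big)^{it}V_1\Big(\frac{a-1/j}{cP}\Big)\overline{V_1\Big(\frac{d+j}{cP}\Big)}V_3\Big(j,\frac{cL}N\Big)dj\,,
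\]
where
\[
V_3(j,v)=\iint V_2(y/j^2)V_2(y)\omega_i(z+vy/j)\omega_i(z)\,dz\,\frac{dy}{y^2}\,.
\]
The function $V_3$ vanishes unless $|j|\asymp1$ and $v\ll1$, and it has bounded derivatives for $v>0$. In particular $cP\ll t/L$.

If $cP\ll1$, then $a,d\ll1$ and $c\ll t^\eps$. Such terms contribute $O(t^\eps)$ trivially. Split the rest smoothly into ranges $cP\asymp X$, where $X\ll t/L$ exceeds a large constant. Then $a,d\asymp X$.

After the factor $(d/a)^{it}$ is removed, the phase satisfies the hypotheses of Lemma \ref{lem:sp} with $F=t/X\gg L$, for each sign of $j$. Its stationary points are the roots $j_\pm$ of $aj^2-2j-d$, and there
\[
\frac{d+j_\pm}{a-1/j_\pm}=j_\pm^2=\frac da\exp\Big(\pm2\,\mathrm{arsinh}\frac1{\sqrt{ad}}\Big).
\]
Up to a negligible error, the range $cP\asymp X$ therefore contributes
\[
\frac1{XF^{1/2}}\sum_\pm\sum_{\gamma\in\Gamma}\mathcal W_\pm\Big(\frac aX,\frac dX,\frac{cP}X\Big)\Big(\frac da\Big)^{it}\exp\Big(\pm2it\,\mathrm{arsinh}\frac1{\sqrt{ad}}\Big)
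\]
with $\mathcal W_\pm$ inert. Trivially this is $O(X^{1+\eps}F^{-1/2})$, which suffices for $X\le t^{1/3}$.

For $X\ge t^{1/3}$ the difference $t\,\mathrm{arsinh}(ad)^{-1/2}-t(ad)^{-1/2}$ can be absorbed into the inert weight. Proposition \ref{prop:S} then gives the bound
\[
t^\eps XF^{-1/2-1/450}=t^{1+\eps}F^{-1/2\theta}\ll t^\eps,
\]
since $F\gg L\ge t^{2\theta}$. This proves the lemma, and with it Theorem \ref{thm:B}.
\end{proof}

\section{The moment for large shifts}\label{sec:large}

Until Section \ref{sec:unsmooth} we assume that $T$ is large and
\[
T^{1/2}\le\delta\le T^6,\qquad T^{2/3}\ll\Delta\le T,\qquad\tilde T=\sqrt{T(T+\delta)}\,.
\]
Let $W$ be smooth, supported in a subinterval of $[T/4,4T]$ of length $O(\Delta)$, with $W^{(j)}\ll_j\Delta^{-j}$.

Write $\zeta(s)=\chi(s)\zeta(1-s)$ and $\kappa(t)=\chi(1/2-it)\chi(1/2+it+i\delta)$. The moment weighted by $W$ is $J(0)$, where
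\[
J(u)=\int W(t)\kappa(t)\zeta^2(1/2+u+it)\zeta^2(1/2+u-it-i\delta)dt\,.
\]
By Stirling's formula $\kappa(t)=\kappa_0(t)e^{i\phi(t)}$, where $\kappa_0=1+O(1/T)$, $\kappa_0^{(j)}\ll T^{-j}$, and
\[
\phi(t)=t\log\frac t{2\pi e}-(t+\delta)\log\frac{t+\delta}{2\pi e}\,.
\]

\subsection{Transforming the weight}
Fix a smooth $\psi$ supported in $[1/16,16]$ and equal to $1$ on $[1/8,8]$. Put $\vartheta(t,x)=\phi(t)-t\log x+(t+\delta)\log(1+x)$ and
\[
U_u(x)=\frac{\psi(\delta x/T)}{(x(1+x))^{1/2+u}}\int W(t)\kappa_0(t)e^{i\vartheta(t,x)}dt\,.
\]
On the support of $U_u$ we have $x(1+x)\asymp(\tilde T/\delta)^2$.

\begin{lem}\label{lem:Xi}
Let $\re z\ge0$. Then
\begin{equation}\label{eq:Xi1}
\Xi(z;U_0)\ll\Delta\tilde T^{-1/2}(1+|z|)^{-1/2}.
\end{equation}
There is an absolute constant $C$ such that, for $|u|\le7$, $|z|\ge1$ and every $j\ge0$,
\begin{equation}\label{eq:Xi2}
\Xi(z;U_u)\ll_jT^C\big(\tilde T/\Delta|z|\big)^{2j}.
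\end{equation}
\end{lem}

\begin{proof}
Write \eqref{eq:kernel} as $k_z=e^{-z\rho}A_z(\rho)$. The function $(\sinh(\rho+v/2)\sinh(v/2))^{-1/2}$ is positive, decreasing in $v$, and at most $(\sinh\rho\sinh(v/2))^{-1/2}$. Minus its $\rho$-derivative has the same properties, with an extra factor $\coth\rho$ in the bound. Estimate the integral trivially if $|z|\le1$. Otherwise split it at $v=1/|z|$ and integrate the tail by parts. This gives
\[
|A_z(\rho)|+\tanh\rho\,|A_z'(\rho)|\ll((1+|z|)\sinh\rho)^{-1/2}.
\]
Now $\sinh\rho\asymp\tilde T/\delta$ on the support of $U_0$. So the size and the total variation of $A_z$ there are $O((\delta/\tilde T)^{1/2}(1+|z|)^{-1/2})$. Moreover $dx/\sqrt{x(1+x)}=d\rho$, and
\[
\partial_\rho^2\vartheta=\frac{\delta x+t(1+2x)}{2x(1+x)}\asymp\delta\,.
\]
The factor $e^{-z\rho}$ has linear phase, and its modulus is monotone and bounded. The second derivative test in $\rho$, followed by trivial integration in $t$, proves \eqref{eq:Xi1}.

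For \eqref{eq:Xi2}, put $\eta=t(1+x)/(x(t+\delta))\asymp1$. Then
\[
\partial_t\vartheta=\log\eta\,,\qquad\partial_x\vartheta=b\,\partial_t\vartheta\,,\qquad\text{where}\quad b=-\frac{t+\delta}{1+x}\cdot\frac{\eta-1}{\log\eta}\,,
\]
and $(t\partial_t)^i(x\partial_x)^jb\ll\delta$. For any compactly supported amplitude $A(t,x)$, integration by parts gives
\[
\partial_x\int Ae^{i\vartheta}dt=\int\big(\partial_xA-\partial_t(bA)\big)e^{i\vartheta}dt\,.
\]
Hence $U_u^{(j)}\ll_jT^C(\delta/\Delta)^j$. Now use $(x(1+x)k_z')'=(z^2-1/4)k_z$ and integrate by parts $2j$ times.
\end{proof}

\subsection{Approximate spectral expansion}
Put $K_0=T^\eps\tilde T/\Delta$, which is at most $\delta/2$. With $s=s_1+s_2$, define
\begin{align*}
M(u)&=\frac{\partial^2}{\partial s_1\partial s_2}\frac{\zeta(1+2u+s-i\delta)\zeta(2u-s-i\delta)}{e^{-2\gamma_0s}\zeta(2+2s)}\int_0^\infty x^{s_1}(1+x)^{s_2}U_u(x)dx\bigg|_{s_1=s_2=0},\\
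E_d(u)&=\sum_{\kappa_f\le K_0}\alpha_fH_f(1/2)^2H_f(1/2+2u-i\delta)\Theta_f(U_u)\,,\\
E_c(u)&=\frac1\pi\int_{-K_0}^{K_0}\frac{|\zeta(1/2+iy)|^4}{|\zeta(1+2iy)|^2}\prod_\pm\zeta(1/2+2u-i\delta\pm iy)\,\Theta(y;U_u)dy\,.
\end{align*}

\begin{lem}\label{lem:exp}
The difference $J(0)-M(0)-E_d(0)-E_c(0)$ is negligible.
\end{lem}

\begin{proof}
First let $|u-3|\le1$. Then, with absolute convergence,
\[
J(u)=\sum_{n,m\ge1}\frac{d(n)d(m)}{n^{1/2+u}m^{1/2+u-i\delta}}\int W(t)\kappa(t)(m/n)^{it}dt\,.
\]
Unless $r=m-n>0$ and $1/8\le\delta n/rT\le8$, the phase has derivative
\[
|\log(m/n)-\log(1+\delta/t)|\gg\min\{1,\delta/T\}\gg T^{1/6}/\Delta\,,
\]
and the integral is negligible. So, up to a negligible error,
\[
J(u)=\sum_{r\ge1}r^{-1-2u+i\delta}\sum_{n\ge1}d(n)d(n+r)U_u(n/r)\,.
\]
Apply Theorem \ref{thm:moto}, sum over $r$, and truncate the spectrum by \eqref{eq:Xi2}. This shows that $J-M-E_d-E_c$ is negligible for $|u-3|\le1$.

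All four functions are holomorphic and $O(T^{O(1)})$ for $|u-3|\le4$, because every zeta factor involving $u$ has an argument of large imaginary part. Hadamard's three circles theorem now shows that the difference is negligible at $u=0$.
\end{proof}

\subsection{Explicit formula}
Let
\[
\mathcal H_\delta(t)=\frac{\partial^2}{\partial s_1\partial s_2}h(s_1+s_2)\Big(\frac t{2\pi}\Big)^{s_1}\Big(\frac{t+\delta}{2\pi}\Big)^{s_2}\bigg|_{s_1=s_2=0}.
\]

\begin{prop}\label{prop:smooth}
We have
\[
J(0)=\int W(t)\mathcal H_\delta(t)dt+O\big(T^\eps(\tilde T\Delta^{-1/2}+\Delta^{1/2}\delta^\theta)\big)\,.
\]
\end{prop}

\begin{proof}
To evaluate $M(0)$, use Cauchy's formula on the circles $|s_i|=1/\log T$ and integrate first in $x$. The phase $\vartheta$ is stationary at $x=t/\delta$, where
\[
\vartheta=-\delta\log\frac\delta{2\pi e}\,,\qquad\partial_x^2\vartheta=\frac\delta{x(1+x)}\,.
\]
In the variable $\log x$ its derivatives are $O(\min\{T,\delta\})$, and the second has exactly this order. By stationary phase, the $x$-integral equals
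\[
\Big(\frac{2\pi}\delta\Big)^{1/2}e^{\pi i/4-i\delta\log(\delta/2\pi e)}\Big(\frac t\delta\Big)^{s_1}\Big(\frac{t+\delta}\delta\Big)^{s_2}\big(1+O(T^{-1/2})\big)\,.
\]
On the other hand, the functional equation gives
\[
\zeta(-s-i\delta)=\Big(\frac\delta{2\pi}\Big)^{1/2+s}e^{-\pi i/4+i\delta\log(\delta/2\pi e)}\zeta(1+s+i\delta)\big(1+O(1/\delta)\big)\,.
\]
Hence $M(0)=\int W\mathcal H_\delta\,dt+O(T^{1/2+\eps})$, and $T^{1/2}\le\tilde T\Delta^{-1/2}$.

For the cusp forms, \eqref{eq:Xi1}, Cauchy's inequality and \eqref{eq:fourth} give
\begin{equation}\label{eq:Ed}
E_d(0)\ll T^\eps\Delta\tilde T^{-1/2}\sum_{K}K^{1/2}\Big(\sum_{\kappa_f\le K}\alpha_f|H_f(1/2+i\delta)|^2\Big)^{1/2},
\end{equation}
where $K$ runs over the numbers $2^{-n}K_0\ge1$. By Theorem \ref{thm:B} this is
\[
\ll T^\eps\Delta^{1/2}(K_0+\delta^\theta)\ll T^\eps(\tilde T\Delta^{-1/2}+\Delta^{1/2}\delta^\theta)\,.
\]

For the continuous spectrum use \eqref{eq:Xi1}, the fourth moment of zeta, and the bound $1/\zeta(1+2iy)\ll\min\{|y|,\log(2+|y|)\}$. For the two factors at height $\delta$ use Bourgain's bound $\zeta(1/2+it)\ll t^{13/84+\eps}$ \cite{Bou}. We obtain $E_c(0)\ll T^\eps\Delta^{1/2}\delta^{13/42}$, and $13/42<\theta$.
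\end{proof}

\subsection{Removing the smoothing}\label{sec:unsmooth}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $\delta\le T^{1/2}$ the theorem is contained in \eqref{eq:Kov}, so let $\delta\ge T^{1/2}$. In $Q_2$, the residue at $0$ and the contribution of $h^*-h$ are $O(\delta^{-1+\eps})$. The residue at $i\delta$ is $O(\delta^\eps)$ times $t^{i\delta}$, with a coefficient independent of $t$. Therefore
\[
\int_1^T(Q_2(t;\delta)-\mathcal H_\delta(t))dt\ll T\delta^{-1+\eps}\ll T^{1/2}\delta^\eps.
\]
By Weyl's bound, the range $t\ll\delta^{1/6}$ contributes $O(\delta^{1/2+\eps})$ to both the moment and the main term. In particular we may assume that $T/\delta^{1/6}$ and $T$ are large.

Put $\Delta_0=\min\{T,\tilde T^{2/3}\}/10$. Take a smooth partition of unity on $[2\delta^{1/6},T-\Delta_0]$, supported in $[\delta^{1/6},T]$, with $O(\log T)$ members of two kinds. The first are dyadic weights at heights $T'\le T$, of width $T'$. The second have width $\Delta$ and lie at distance $\asymp\Delta$ from $T$, where $\Delta_0\ll\Delta\le T$. Proposition \ref{prop:smooth} applies to each member.

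Since the integrand is non-negative, the remaining piece at $T$ is bounded by the moment with one further weight of width $O(\Delta_0)$, to which the proposition also applies. Altogether
\[
E(T;\delta)\ll\delta^\eps\big(\Delta_0+\tilde T\Delta_0^{-1/2}+\delta^{1/2}+T^{1/2}\delta^\theta\big)
\ll\delta^\eps\big(\tilde T^{2/3}+\delta^{1/2}+T^{1/2}\delta^\theta\big)\,.
\]
Finally $\tilde T^{2/3}\ll T^{2/3}+(T\delta)^{1/3}$, and $(T\delta)^{1/3}\le T^{1/2}\delta^\theta$ for $\delta\le T^6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
The Vinogradov--Korobov zero-free region gives $h(0)\gg(\log\delta)^{-2}$ and $h^{(j)}(0)/h(0)=o(\log^j\delta)$ for $j=1,2$. Hence
\[
\int_1^T\mathcal H_\delta(t)dt\sim h(0)\,T\log T\log(T+\delta)\,,
\]
and all the error terms are smaller by a power of $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:avg}]
Repeat the proof of Theorem \ref{thm:A} with one partition for all $\delta\in[Y,2Y]$, and average $|E_d(0)|$ and $|E_c(0)|$ over $\delta$. By \eqref{eq:afe}, the mean value theorem for Dirichlet polynomials and the standard bound $\sum_{r\le x}\lambda_f(r)^2\ll x(\kappa_fx)^\eps$,
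\[
\frac1Y\int_Y^{2Y}\sum_{\kappa_f\le K}\alpha_f|H_f(1/2+i\delta)|^2d\delta\ll Y^\eps K^2\qquad(K\le Y/2)\,.
\]
So the mean of \eqref{eq:Ed} is $O(Y^\eps\tilde T\Delta^{-1/2})$. In $E_c(0)$ the second moment of zeta replaces Bourgain's bound and gives $O(Y^\eps\Delta^{1/2})$. The term $T^{1/2}\delta^\theta$ thus disappears. What remains is $O(Y^\eps((T(T+Y))^{1/3}+Y^{1/2}))$, and $Y^{1/2}\le(TY)^{1/3}$ for $Y\le T^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bet} S. Bettin, \emph{The second moment of the Riemann zeta function with unbounded shifts}, Int. J. Number Theory 6 (2010).
\bibitem{BH} V. Blomer and G. Harcos, \emph{The spectral decomposition of shifted convolution sums}, Duke Math. J. 144 (2008).
\bibitem{BI} E. Bombieri and H. Iwaniec, \emph{On the order of $\zeta(1/2+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
\bibitem{Bou} J. Bourgain, \emph{Decoupling, exponential sums and the Riemann zeta function}, J. Amer. Math. Soc. 30 (2017).
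\bibitem{BM} R. Bruggeman and Y. Motohashi, \emph{A new approach to the spectral theory of the fourth moment of the Riemann zeta-function}, J. Reine Angew. Math. 579 (2005).
\bibitem{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem{GZK} S. Guo and P. Zorin-Kranich, \emph{Decoupling for moment manifolds associated to Arkhipov--Chubarikov--Karatsuba systems}, Adv. Math. 360 (2020).
\bibitem{HB} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. 296 (2017).
\bibitem{HMQ} R. Holowinsky, R. Munshi and Z. Qi, \emph{Beyond the Weyl barrier for $\mathrm{GL}(2)$ exponential sums}, arXiv:2104.05157.
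\bibitem{HMSS} R. Holowinsky, R. Munshi, P. Sharma and J. Streipel, \emph{Sub-Weyl bound for $\mathrm{GL}(2)$ via trivial delta}, preprint (2025).
\bibitem{Ing} A. E. Ingham, \emph{Mean-value theorems in the theory of the Riemann zeta-function}, Proc. London Math. Soc. 27 (1928).
\bibitem{Iwa} H. Iwaniec, \emph{Fourier coefficients of cusp forms and the Riemann zeta-function}, S\'em. Th\'eorie des Nombres de Bordeaux (1979--80).
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{Jut87} M. Jutila, \emph{Lectures on a Method in the Theory of Exponential Sums}, Tata Institute, 1987.
\bibitem{Jut04} M. Jutila, \emph{The spectral mean square of Hecke $L$-functions on the critical line}, Publ. Inst. Math. (Beograd) 76 (2004).
\bibitem{KPY} E. M. K{\i}ral, I. Petrow and M. Young, \emph{Oscillatory integrals with uniformity in parameters}, J. Th\'eor. Nombres Bordeaux 31 (2019).
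\bibitem{Kov} V. Kovaleva, \emph{Correlations of the squares of the Riemann zeta on the critical line}, arXiv:2401.13725.
\bibitem{Leb} N. N. Lebedev, \emph{Special Functions and Their Applications}, Dover, 1972.
\bibitem{Mot93} Y. Motohashi, \emph{An explicit formula for the fourth power mean of the Riemann zeta-function}, Acta Math. 170 (1993).
\bibitem{Mot94} Y. Motohashi, \emph{The binary additive divisor problem}, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\end{thebibliography}

\end{document}
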